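# Wave operators for $L^{n/2}$ potentials: $L^p$ bounds, the dilation formula and Levinson's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave operators of $-\Delta+V$ on $\mathbb R^n$, $n\ge3$, for an arbitrary real potential in the scale-invariant space $L^{n/2}$. Zero-energy eigenvalues and resonances are allowed. For $n=3$, the wave operators and their adjoints are bounded on $L^p$ for $3/2<p<3$, and this range is sharp. An analogous theorem holds in higher dimensions. We also prove, for the whole class $L^{n/2}$, the formula of Richard and Tiedra de Aldecoa (with an explicit correction for four-dimensional resonances) and Levinson's theorem. No resolvent expansion is used.

## 1. Results

Throughout, $n\ge3$, $V\in L^{n/2}(\mathbb R^n)$ is real, $H_0=-\Delta$, and $H=H_0+V$ is the form sum. The wave operators
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$$
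exist and are complete. There is no singular continuous spectrum [IS] and no positive eigenvalue [IJ]. Let $S=W_+^*W_-$, with scattering matrix $S(\lambda)$ on $\mathfrak h=L^2(\mathbb S^{n-1})$.

The space of *zero modes*
$$\mathcal N=\{\psi\in\dot H^1(\mathbb R^n):-\Delta\psi+V\psi=0\}$$
is finite-dimensional. We say that $H$ has a *resonance* if $\mathcal N\not\subset L^2$. Let $N$ be the number of eigenvalues of $H$, counted with multiplicity and including zero. It is finite by the Cwikel–Lieb–Rozenblum bound. Put
$$I_n=\Big\{p:\ \Big|\frac1p-\frac12\Big|<\frac1{n(n-1)}\Big\},\qquad\text{so that } I_3=(3/2,3).$$
Call $V$ *exceptional* if $n=4$ and some zero mode lies in no $L^r$ with $r<2$.

**Theorem 1.** If $V$ is not exceptional, then $W_\pm$ and $W_\pm^*$ are bounded on $L^p(\mathbb R^n)$ for all $p\in I_n$. If $V$ is exceptional, then $W_\pm$ are bounded for $p\in I_4$ with $p\le2$.

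The exception is necessary: a four-dimensional resonance destroys boundedness for $p>2$, even for rapidly decaying $V$ [Y3]. For non-exceptional $V$, the identity $f(H)P_{\rm ac}=W_\pm f(H_0)W_\pm^*$ transfers all free estimates in this range to $H$. For example, every real $V\in L^{3/2}(\mathbb R^3)$ satisfies
$$\|e^{-itH}P_{\rm ac}\|_{L^{p'}\to L^p}\le C|t|^{-3(1/2-1/p)},\qquad 2\le p<3 .$$

Let $A$ be the generator of dilations, $P_0$ the projection onto the constants in $\mathfrak h$, and
$$R(a)=\tfrac12\big(1+\tanh\pi a-i/\cosh\pi a\big).$$
We write $\equiv$ for equality modulo compact operators on $L^2$.

**Theorem 2.**

(a) $S(\lambda)$ extends norm-continuously to $[0,\infty]$, with $S(\infty)=1$. One has $S(0)=1-2P_0$ if $n=3$ and $H$ has a resonance, and $S(0)=1$ otherwise.

(b) Unless $n=4$ and $H$ has a resonance,
$$W_-\equiv1+R(A)(S-1),\qquad W_+\equiv1+(1-R(A))(S^*-1).\tag{1}$$
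In the remaining case (1) holds after subtracting the operator $\mathcal C$ of (15) from both right-hand sides.

(c) The regularized determinant $\det_nS(\lambda)$ is continuous and nonzero on $[0,\infty]$. If $2\delta(\lambda)$ is a continuous choice of its argument, then
$$\frac{\delta(0)-\delta(\infty)}\pi=N+\begin{cases}1/2&n=3\text{ with a resonance},\\ 1&n=4\text{ with a resonance},\\ 0&\text{otherwise.}\end{cases}$$

**Theorem 3 (sharpness).**

(a) For $n=3$ there is a bounded, compactly supported $V$ such that $W_-$ and $W_-^*$ are both bounded on $L^p$ only if $3/2<p<3$.

(b) There is a potential with $|V|\le C\langle x\rangle^{-2}$ for which they are both bounded only if $p=2$. There is another such potential for which (1) fails. These potentials lie in weak $L^{n/2}$ and in every $L^r$ with $r>n/2$.

(c) Let $n=3$, and let $1<p<6/5$ or $6<p<\infty$. There are $V$ of arbitrarily small $L^{3/2}$ norm for which $W_\pm$ are unbounded on $L^p$.

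### Previous results

Here $\sigma$ denotes the exponent in a hypothesis $|V|\le C\langle x\rangle^{-\sigma}$.

*$L^p$ bounds.* When $\mathcal N=0$, Yajima [Y1] proved boundedness for all $p$. His method needs $\sigma>n+2$ and, in higher dimensions, some smoothness, which cannot be dropped [EGG]. For $n=3$ and $\mathcal N=0$, Beceanu [B] and Beceanu–Schlag [BS] obtain all $p$ in larger classes. One of these is the proper subspace of $L^{3/2}$ defined by $\sum_j2^{j/2}\|V\|_{L^2(|x|\sim2^j)}<\infty$. Threshold singularities have been treated for rapidly decaying potentials [Y2, Y3, GG]. The most recent work [CMY] assumes $\sigma>n+4$ for a zero eigenvalue.

To my knowledge, no bound with $p\ne2$ was known for general $V\in L^{n/2}$, even for small $V$. Our range of $p$ is smaller than in those works. Theorem 3(c) shows that the full range is false in $L^{3/2}$.

*The dilation formula and Levinson's theorem.* Richard and Tiedra de Aldecoa [RT] proved (1) for $n=3$ and $\sigma>7$. This validated the topological Levinson theorem of Kellendonk and Richard [KR]. They also suggested that their factorization of $W_--1$ might yield mapping properties.

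Alexander and Rennie [AR1, AR2] assume $\sigma>5$ for $n=3$, $\sigma>12$ for $n=4$, and $\sigma>(3n+4)/2$ for $n\ge5$. The values of $S(0)$ and the resonance corrections were known under strong decay [JK, Ne, AR1, AR2]. A Levinson theorem is also known for an exact inverse-square tail plus a rapidly decaying term [JNW]. These results rest on low-energy expansions, which are unavailable in $L^{n/2}$.

### Method

We start from a factorization as in [RT]. The first new idea is to regard functions of the energy as radial functions on a second copy of $\mathbb R^n$. Kato's smoothing estimates [Ka] can then be interpolated with elementary $L^r$ estimates. The second is to replace threshold expansions by a dichotomy for zero modes and a Schur complement built from truncated zero modes.

Lemma 2 is a Wiener-type lemma; compare [B] and the localization of multipliers in [Hö]. Schur complements at thresholds are standard [JN]. Lemma 5 is a three-annulus argument.

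## 2. The stationary formula

Set
$$\nu=\frac{n-2}2,\qquad q=\frac{2n}{n-2},\qquad q_0=\frac{2(n+1)}{n-1},\qquad \lambda=k^2 .$$
Functions of $k$ are also regarded as functions of $\lambda$. Let $\mathcal H=L^2(\mathbb R^n)$ and $v=|V|^{1/2}\in L^n$. Let $J=\operatorname{sgn}V$, with $J=1$ where $V=0$. Multiplication by $v$ maps $L^q\to L^2\to L^{q'}$. Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a vector $z$ we write $z^*=\langle z,\cdot\rangle$.

We identify $\mathcal H$ with $L^2(\mathbb R_+;\mathfrak h)$ through
$$(\Gamma(\lambda)f)(\omega)=2^{-1/2}k^\nu\hat f(k\omega).$$
Then $A=-2A_+$, where $A_+$ generates $U_tu(\lambda)=e^{t/2}u(e^t\lambda)$.

Let $G^\pm_\lambda=(H_0-\lambda\mp i0)^{-1}$. The same letters denote the convolution kernels, and $G_0(x)=c_n|x|^{2-n}$. We use the following classical facts.

* The kernel satisfies
$$G^+_\lambda(x)=|x|^{2-n}h(k|x|),\qquad |(t\partial_t)^j(e^{-it}h(t))|\le C_j(1+t)^{(n-3)/2}.\tag{2}$$
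* (Stein–Tomas.) $\big\|\int_{\mathbb S^{n-1}}e^{ikx\cdot\omega}f(\omega)\,d\omega\big\|_{q_0}\le Ck^{-n/q_0}\|f\|_{\mathfrak h}$.
* ([KRS].) The free resolvent is uniformly bounded from $L^{q'}$ to $L^q$, and $G_1^\pm:L^{q_0'}\to L^{q_0}$ is bounded.
* For $\varphi\in C_c^\infty(\mathbb R_+)$,
$$\|e^{it|D|}\varphi(|D|)\|_{L^p\to L^p}\le C(1+|t|)^{(n-1)|1/p-1/2|}.\tag{3}$$

Define
$$Z(\lambda)=\Gamma(\lambda)v,\qquad M(\lambda)=J+vG^+_\lambda v .$$
Both $Z$ and $M-J$ are compact-valued and norm continuous on $[0,\infty]$, with $Z(0)=Z(\infty)=0$ and $M(\infty)=J$. Moreover, $M(\lambda)$ is the norm limit of its values in the upper half-plane. These facts are classical for $v\in C_c^\infty$. They follow in general by approximation in $L^n$, using [KRS] and $\pi Z^*Z=\operatorname{Im}M$.

By [IS, Theorem 1.3] and [IJ], $(H-\lambda-i\varepsilon)^{-1}:L^{q'}\to L^q$ is bounded uniformly in $\varepsilon$, locally in $\lambda>0$. Since $M(z)^{-1}=J-Jv(H-z)^{-1}vJ$, the operator $M(\lambda)$ is invertible for $\lambda>0$. At zero, $\psi\mapsto Jv\psi$ is a bijection from $\mathcal N$ onto $\ker M(0)$, with inverse $-G_0v$.

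Let $\Theta$ be the bounded operator on $L^2(\mathbb R_+)$ with kernel $(2\pi i)^{-1}(\mu-\lambda-i0)^{-1}$. Put $B=M^{-1}Z^*$. On vectors $f$ with compact energy support in $(0,\infty)$,
$$W_--1=-2\pi i\,Z\,\Theta\,B,\qquad S-1=-2\pi i\,ZB.\tag{4}$$

To check this, put $u(t)=e^{-itH}W_-f$. Local $H$-smoothness of $v$ gives $F=Jvu\in L^2(\mathbb R;\mathcal H)$, and
$$u(t)=e^{-itH_0}f-i\int_{-\infty}^te^{-i(t-s)H_0}vF(s)\,ds .$$
Write $F(t)=\int e^{-it\lambda}\tilde F(\lambda)\,d\lambda$. Multiplying by $v$ gives $M\tilde F=Z^*f$. Setting $t=0$ gives the first formula in (4). Applying $e^{itH_0}$ and letting $t\to+\infty$ gives the second.

Since $W_+f=\overline{W_-\bar f}$, it suffices to prove $L^p$ bounds for $W_-$.

## 3. A multiplier calculus

Identify $u\in L^2(\mathbb R_+)$ with the radial function on $\mathbb R^n$ whose spectral representation is $u(\lambda)|\mathbb S^{n-1}|^{-1/2}$. Let $X_p$ be the space of radial $L^p$ functions under this identification. To functions of $\lambda$ we attach a norm according to their values:
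$$\mathbb C:\ X_p,\qquad\mathfrak h:\ L^p(\mathbb R^n),\qquad\mathcal H:\ L^2(\mathbb R^n_x;X_p).$$

Let $m(\lambda)$ be a function with values in the operators between two of $\mathbb C,\mathfrak h,\mathcal H$. Let $\|m\|_{(p)}$ be the norm of multiplication by $m$ between the corresponding spaces. Thus $\|m\|_{(2)}=\sup\|m(\lambda)\|$. Call $m$ a **multiplier** if $\|m\|_{(p)}<\infty$ for all $p\in I_n$.

Products and adjoints of multipliers are multipliers. By interpolation of mixed norms [BP], if $p$ lies strictly between $2$ and $r$, then
$$\|m\|_{(p)}\le\|m\|_{(r)}^\theta\|m\|_{(2)}^{1-\theta}\quad\text{with }\theta=\theta(p,r)\in(0,1).\tag{5}$$

The following are multipliers.

* The constant operator $J$, constant vectors $\mathbb C\to\mathcal H$, and hence constant finite-rank operators on $\mathcal H$.
* *Symbols*, meaning scalar functions with all $(k\partial_k)^jm$ bounded. By Mikhlin's theorem they act on $X_r$ for all $1<r<\infty$.
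* Indicator functions of intervals, acting on $\mathbb C$- or $\mathcal H$-valued functions, with uniform bounds. This is Herz's theorem [He] that the ball multiplier is bounded on $X_p$ for $|1/p-1/2|<1/(2n)$.

Sharp cutoffs are never applied as multipliers $\mathfrak h\to\mathfrak h$, where they would be unbounded.

**Lemma 1.** For $p\in I_n$, multiplication by $\Gamma(\lambda)^*$ is bounded from $L^p$ to $L^q_x(X_p)$, and multiplication by $G_\lambda^\pm$ is bounded from $L^{q'}_x(X_p)$ to $L^q_x(X_p)$. Hence $Z^*$, $Z$ and $M$ are multipliers.

*Proof.* Put $\theta=1-q_0/q=2/(n(n-1))$. The condition $p\in I_n$ says exactly that $1/p=(1-\theta)/2+\theta/r$ for some $1<r<\infty$.

Let $T_\zeta f(x)$ be the radial part of the function $y\mapsto(|D|^\zeta f)(x+y)$. For $\operatorname{Re}\zeta=0$, Jensen's inequality and Mikhlin's theorem give
$$T_\zeta:L^r\to L^\infty_x(X_r),$$
with polynomial growth in $\zeta$. As a function of the energy,
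$$T_\zeta f(x)(\lambda)=c\,k^\zeta\int_{\mathbb S^{n-1}}e^{ikx\cdot\omega}(\Gamma(\lambda)f)(\omega)\,d\omega .$$
So for $\operatorname{Re}\zeta=n/q_0$, Minkowski's inequality and Stein–Tomas give
$$T_\zeta:L^2\to L^{q_0}_x(X_2).$$
Apply Stein interpolation, first inserting a uniformly bounded family of symbols that cut off to compact subsets of $k>0$. At $\zeta=(1-\theta)n/q_0=\nu$ we obtain $T_\nu:L^p\to L^q_x(X_p)$. The operator $T_\nu$ is a constant multiple of $\Gamma^*$.

Next write
$$G^+_\lambda(x)=|x|^{2-n}(\chi h)(k|x|)+k^{n-2}F(k|x|).$$
The functions $k\mapsto(\chi h)(k|x|)$ are symbols uniformly in $x$. So the first term is bounded by the Hardy–Littlewood–Sobolev (HLS) inequality.

For the second term, consider convolution in $x$ with $k^\zeta F(k|x|)$. The function $F$ vanishes on $[0,1]$. By (2) and (3), its dyadic piece at $2^j$ has norm at most
$$C2^{-j(n-1)(1/2-|1/r-1/2|)}$$
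on $X_r$. These bounds are summable and invariant under dilation. So for $\operatorname{Re}\zeta=0$ the convolution maps $L^1_x(X_r)\to L^\infty_x(X_r)$.

Convolution with $F(|x|)$ maps $L^{q_0'}\to L^{q_0}$, by [KRS] and Young's inequality, because $G_1^+-F(|\cdot|)\in L^{q_0/2}$. By scaling and Minkowski's inequality, for $\operatorname{Re}\zeta=2n/q_0$ our family maps $L^{q_0'}_x(X_2)\to L^{q_0}_x(X_2)$. Interpolation gives the claim at $\zeta=2n/q=n-2$. The kernel $G^-_\lambda$ is the complex conjugate. ∎

**Lemma 2.** Let $\Lambda\subset[0,\infty]$ be a closed interval.

(a) Suppose $m\in C(\Lambda)$ has no zero and $\|1_\Lambda m\|_{(r)}<\infty$ for some $r\in I_n$. Then $\|1_\Lambda/m\|_{(p)}<\infty$ for $p$ strictly between $2$ and $r$.

(b) Let $T$ be a norm-continuous function on $\Lambda$ with values in the compact operators on $\mathcal H$. If $1_\Lambda T$ is a multiplier and each $J+T(\lambda)$ is invertible, then $1_\Lambda(J+T)^{-1}$ is a multiplier.

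*Proof.* (a) Split $\Lambda$ into finitely many intervals $\Lambda_j\ni\lambda_j$ on which $m$ oscillates by at most $\eta$. Herz's theorem and (5) give
$$\|1_{\Lambda_j}(m/m(\lambda_j)-1)\|_{(p)}\le C\eta^{1-\theta},$$
with $C$ independent of the partition. For small $\eta$, sum a Neumann series on each $\Lambda_j$.

(b) We omit the factor $1_\Lambda$. Given $p\in I_n\setminus\{2\}$, choose $r,r_1\in I_n$ so that $2,p,r,r_1$ is strictly monotone. Let $P_j$ average over the dyadic cubes of side $2^{-j}$ in $[-2^j,2^j]^n$. These finite-rank projections tend strongly to $1$, and they are contractions on every $L^2_x(X_s)$.

Put $T'=T(1-P_j)$. As $j\to\infty$, we have $\|T'\|_{(2)}\to0$ by compactness, while $\|T'\|_{(r_1)}$ stays bounded. By (5), $L=(J+T')^{-1}$ has finite $(r)$-norm for large $j$. Now
$$(J+T)^{-1}=\big[1-LTP_j(1+P_jLTP_j)^{-1}P_j\big]L .$$
The remaining inverse is that of a continuous, invertible, finite matrix. Apply Cramer's rule and (a). ∎

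Call a smooth function $\ell(k)>0$ *slowly varying* if it is constant for large $k$ and $(k\partial_k)^j\log\ell\to0$ as $k\to0$ for all $j\ge1$. Then
$$\ell(k)/\ell(k')\le C_\eta\max(k/k',k'/k)^\eta\quad\text{for every }\eta>0.$$
For $\rho=k^b\ell$ put $\Theta_\rho=\rho\,\Theta\,\rho^{-1}$. Let $s_p=n(1/p-1/2)$, and note that $|s_p|<1/2$ on $I_n$.

**Lemma 3.** If $1<p<\infty$ and $|b-s_p|<1$, then $\Theta_\rho$ is bounded on $X_p$.

*Proof.* The substitution $\lambda=e^t\mu$ gives
$$\Theta_\rho=\frac12-\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{m_tU_t}{2\sinh(t/2)}\,dt,\qquad m_t(\mu)=\frac{\rho(\mu)}{\rho(e^t\mu)} .$$
The dilations $e^{-ts_p/2}U_t$ are isometries of $X_p$. The symbol seminorms of $m_t$ are $O(e^{-bt/2+\eta|t|})$ for every $\eta>0$. So the integral over $|t|\ge1$ converges absolutely.

For $|t|\le1$, the seminorms of $m_t-1$ are $O(|t|)$. The integrand is therefore $t^{-1}e^{-ts_p/2}U_t+O(1)$. The principal value of the first term is a truncated Hilbert transform in the variable $\log|y|$, which is bounded. ∎

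If $\mathcal N=0$, Theorem 1 already follows from (4) and Lemmas 1–3.

**Lemma 4.** Let $\rho=k^b\ell$ with $|b|<1$. Let $F$ be compact-valued and norm continuous on $[0,\infty]$. Assume that $b=1/2$ or that $F(0)=F(\infty)=0$. Then $F\Theta_\rho\equiv R(A)F$.

*Proof.* The Mellin transform gives $\Theta_{k^b}=\vartheta_b(A)$, where
$$\vartheta_b(a)=\tfrac12\big(1-i\cot\tfrac\pi2(1-b-ia)\big).$$
Every $\vartheta_b$ has limits $0$ at $-\infty$ and $1$ at $+\infty$, and $\vartheta_{1/2}=R$.

We use the following criterion, which follows from Schur's test and truncation to Hilbert–Schmidt kernels.

**(K)** A kernel on $\mathbb R^2$ defines a compact operator if it is $O(e^{-c|s-s'|})$ for some $c>0$ and tends to zero as $|s|\to\infty$ with $s-s'$ bounded.

In the variables $s=\log\mu$, $s'=\log\lambda$, the kernel of $\Theta_\rho-\Theta_{k^b}$ is
$$\frac{e^{b(s-s')/2}}{4\pi i\sinh((s-s')/2)}\Big(\frac{\ell(\mu)}{\ell(\lambda)}-1\Big),$$
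which satisfies (K). Also, $A$ is a multiple of $-i\partial_s$.

For scalar $F$, the commutator $[F,R(A)]$ is compact by Cordes' theorem. The product $F(\vartheta_b-R)(A)$ is compact when $F$ vanishes at both ends. Operator-valued $F$ are handled by uniform approximation with sums of scalar functions times constant compact operators, as in [RT]. ∎

## 4. Zero modes

Let $\Omega_j=\{2^j\le|x|<2^{j+1}\}$ for $j\in\mathbb Z$. For real $\psi\in\mathcal N$ put
$$\alpha_j=2^{j\nu}\|\psi\|_{L^q(\Omega_j)},\qquad\gamma_j=-\int_{|x|<2^j}V\psi,\qquad d_j=2^{j\nu}\|\psi-\gamma_jG_0\|_{L^q(\Omega_j)} .$$
The flux $\gamma_j$ need not converge, because $V\psi$ need not be integrable.

**Lemma 5.** As $j\to\infty$, every real zero mode is of one of two kinds:

* *fast*: $\alpha_j=O(2^{-\theta j})$ for every $\theta<1$;
* *slow*: $\gamma_j\ne0$ eventually, $\gamma_{j+1}/\gamma_j\to1$, and $d_j=o(|\gamma_j|)$.

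The fast modes form a subspace of codimension at most one.

*Proof.* All constants below are independent of $\psi$. Testing the equation against $\eta^2\psi$ gives
$$\int|\nabla(\eta\psi)|^2+\int V\eta^2\psi^2=\int|\nabla\eta|^2\psi^2 .$$
Take $\eta$ rising from $0$ to $1$ across $\Omega_j$. The $L^{n/2}$ norm of $V$ is small near infinity. So for large $j$, Sobolev's inequality yields
$$\|\psi\|_{L^q(|x|>2^{j+1})}+\|\nabla\psi\|_{L^2(|x|>2^{j+1})}\le C\|\psi\|_{L^q(\Omega_j)}.\tag{6}$$
In particular, $\alpha_l\le C2^{\nu(l-j)}\alpha_j$ for $l>j$.

Let $\epsilon_l=\|V\|_{L^{n/2}(\Omega_l)}$. Then $\epsilon_l\to0$ and $\|V\psi\|_{L^1(\Omega_l)}\le C\epsilon_l\alpha_l$. In the identity $\psi=-G_0*(V\psi)$, take $x\in\Omega_j$ and split the integral into the regions $y\in\Omega_l$.

* For $l\le j-2$, use $|G_0(x-y)-G_0(x)|\le C2^{l-j}G_0(x)$.
* For $|l-j|\le1$, use HLS.
* For $l\ge j+2$, use $G_0(x-y)\le C2^{-2\nu l}$.

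This gives
$$d_j+|\gamma_{j+1}-\gamma_j|\le C\sum_{l\le j}2^{l-j}\epsilon_l\alpha_l+C\sum_{l>j}2^{-2\nu(l-j)}\epsilon_l\alpha_l .$$

Fix $\theta\in(0,1)$ and put $y_j=\sup_{l\le j}2^{-\theta(j-l)}\alpha_l$. For large $j$ we obtain
$$d_j+|\gamma_{j+1}-\gamma_j|\le\eta_jy_j,\qquad\big|\alpha_j-c_0|\gamma_j|\big|\le d_j .\tag{7}$$
Here $\eta_j\to0$ independently of $\psi$, and $c_0=\|G_0\|_{L^q(\Omega_0)}$.

Call $j$ a *peak* if $\alpha_j=y_j>0$. At a large peak, (6) gives $y_{j+1}\le C\alpha_j$. Then (7) gives $\alpha_{j+1}/\alpha_j=1+O(\eta_j+\eta_{j+1})$. So there is $j_0$, independent of $\psi$, such that a peak $j\ge j_0$ has $\gamma_j\ne0$ and is followed by a peak at $j+1$.

If such a peak exists, (7) shows that $\psi$ is slow. Otherwise $y_{j+1}=2^{-\theta}y_j$ for all $j\ge j_0$. Since $\theta$ was arbitrary, a mode that is not slow is fast.

Finally, take a two-dimensional space of real modes. For each $L\ge j_0$, choose an element of it with $\|\psi\|_q=1$ and $\gamma_L=0$. It has no peak in $[j_0,L]$, so $\alpha_j\le C2^{-\theta j}$ there. A limit point as $L\to\infty$ is nonzero and not slow, hence fast. ∎

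Fix $\varepsilon\in(0,1/4)$. Fast modes, and slow modes when $n\ge5$, satisfy
$$\|\psi\|_{L^q(\Omega_j)}\le C2^{-j(3/2-\varepsilon)},$$
so they lie in $L^2$. Choose a real $L^2$-orthonormal basis $(\psi_j)_{j\ge1}$ of these modes, and set $\sigma_j=k^{3/2-\varepsilon}$.

If $n\in\{3,4\}$, one slow mode $\psi_0$ may be needed to complete a basis of $\mathcal N$. We call it the *monopole*. For $n=4$ the products $\psi_0\psi_j$ with $j\ge1$ are integrable, and we arrange that $\int\psi_0\psi_j=0$.

Change the sign of $\psi_0$ if necessary, and interpolate $\log\gamma_j$ smoothly. This gives a slowly varying $\ell$ with $\ell(2^{-j})=\gamma_j$ for large $j$. Set $\sigma_0=k^\nu\ell$. By Lemma 5 and (6), for all $i$ and all $l\in\mathbb Z$,
$$\|\psi_i\|_{L^q(\Omega_l)}+\|\nabla\psi_i\|_{L^2(\Omega_l)}\le C\sigma_i(2^{-l}).\tag{8}$$
Moreover,
$$k^{2-n}\ell(k)^{-1}\psi_0(\cdot/k)\longrightarrow G_0\quad\text{in }H^1_{\rm loc}(\mathbb R^n\setminus0)\text{ as }k\to0.\tag{9}$$
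Indeed, Lemma 5 gives convergence in $L^q_{\rm loc}$. The Laplacians tend to zero in $L^{q'}_{\rm loc}$, so interior elliptic estimates give (9).

It follows that for $n=3$ a monopole exists exactly when there is a resonance. For $n=4$ it exists exactly when $V$ is exceptional, and it may or may not lie in $L^2$. For $n\ge5$ there is no resonance.

## 5. The threshold

Let $\chi_k(x)=\chi(k|x|)$ and define
$$a_i=\chi_k\psi_i,\qquad g_i=(-\Delta+V-\lambda)a_i=-2\nabla\chi_k\cdot\nabla\psi_i-(\Delta\chi_k)\psi_i-\lambda a_i,$$
$$\phi_i=Jv\psi_i,\qquad\beta_i=\phi_i-Jva_i,\qquad c_i^\pm=vG^\pm_\lambda g_i .$$
Since $a_i$ has compact support, $G^\pm_\lambda(H_0-\lambda)a_i=a_i$ and $\Gamma(\lambda)(H_0-\lambda)a_i=0$. This gives the exact identities
$$\begin{gathered}MJva_i=c_i^+,\qquad M^*Jva_i=c_i^-,\qquad ZJva_i=\Gamma g_i,\\ \langle Jva_i,MJva_j\rangle=\int(G^+_\lambda g_i-a_i)\,g_j .\end{gathered}\tag{10}$$

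**Lemma 6.** The functions $\beta_i/\sigma_i$ and $c_i^\pm/\sigma_i$ are multipliers $\mathbb C\to\mathcal H$, and they tend to zero as $k\to0$. The function $\Gamma g_i/\sigma_i$ is a multiplier $\mathbb C\to\mathfrak h$. The function $(\sigma_i\sigma_j)^{-1}\int g_jG^+_\lambda g_i$ is a symbol.

*Proof.* Drop the index $i$. Let $K\in2^{\mathbb Z}$ and $w(t)=\min(t,1/t)^{1/6}$. For $K/4\le k\le4K$, all $k\partial_k$-derivatives of $(1-\chi_k)\psi/\sigma$ and of $g/\sigma$ are bounded, respectively, by constants times
$$\mathsf b_K=\frac{|\psi|\,1_{K|x|\ge1/4}}{\sigma(K)},\qquad\mathsf g_K=\frac{K|\nabla\psi|\,1_{1/4\le K|x|\le8}+K^2|\psi|\,1_{K|x|\le8}}{\sigma(K)} .$$
The ratio $\sigma(2^{-l})/\sigma(K)$ is $O((2^lK)^{-1/4})$ for $2^lK\ge1$, and $O((2^lK)^{-3/2})$ for $2^lK\le1$. So (8) and Hölder's inequality give
$$\|\mathsf b_K\|_{L^q(\Omega_l)}+\|\mathsf g_K\|_{L^{q'}(\Omega_l)}\le Cw(2^lK),\qquad\|\mathsf g_K\|_1\le CK^{-\nu}.$$

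Recall that $g$ is supported in $k|x|\le2$. The last assertion of the lemma now follows from (2) and HLS. The $L^1$ bound shows that $|\xi|^\nu\hat g(\xi)/\sigma$, evaluated at $k=|\xi|$, satisfies Mikhlin's conditions. This proves the assertion about $\Gamma g/\sigma$.

Let $F(x,k)$ be either $(1-\chi_k)\psi/\sigma$ or $G^\pm_\lambda g/\sigma$. Localize it smoothly to $K/4\le k\le4K$. For fixed $x$, both its supremum and its multiplier norm on $X_p$ are at most $C\mathsf F_K(x)$. In the first case $\mathsf F_K=\mathsf b_K$. In the second case we may take
$$\mathsf F_K=\Big(|x|^{2-n}(1+K|x|)^{\frac{n-3}2+\frac13}\Big)*\mathsf g_K ,$$
by (2), (3) and the inequality $(n-1)|1/p-1/2|<1/3$.

In both cases,
$$\|\mathsf F_K\|_{L^q(\Omega_l)}\le Cw(2^lK).\tag{11}$$
In the second case, for $2^lK\ge16$, this follows from the bound on $\|\mathsf g_K\|_1$. For $2^lK<16$ it follows because $G_0:L^{q'}(\Omega_{l'})\to L^q(\Omega_l)$ has norm $O(2^{-\nu|l-l'|})$.

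Let $u_K$ be the Littlewood–Paley pieces of $u\in X_p$. By (11) and Young's inequality for sequences,
$$\|Fu\|_{L^q_x(X_p)}\le C\Big\|\sum_K\mathsf F_K\|u_K\|_{X_p}\Big\|_q\le C\Big(\sum_K\|u_K\|_{X_p}^q\Big)^{1/q}\le C\|u\|_{X_p}.$$
The last step uses $q\ge\max(2,p)$. Hence $vF$ is a multiplier. Finally,
$$\|v\mathsf F_K\|_2\le C\sum_l\|v\|_{L^n(\Omega_l)}\,w(2^lK)\to0\quad\text{as }K\to0.\qquad∎$$

Consequently
$$z_i:=Z\phi_i/\sigma_i=(\Gamma g_i+Z\beta_i)/\sigma_i$$
is a multiplier.

We next compute three limits for the monopole. By (8) and (9), as $k\to0$,
$$k^{-n}\ell^{-1}g_0(\cdot/k)\longrightarrow g_*=(H_0-1)(\chi_1G_0)-\delta_0$$
in $L^{q'}$, where $\delta_0$ is the Dirac mass. For $n=3$ the convergence holds in $L^2$, as does that of the rescaled $a_0$ to $\chi_1G_0$. Therefore
$$z_0\to z_*:=\Gamma(1)g_*=-2^{-1/2}(2\pi)^{-n/2},\tag{12}$$
which is a constant function on the sphere.

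For $n=3$, the identity $G_1^+g_*=\chi_1G_0-G_1^+(\cdot)$ gives
$$\sigma_0^{-2}\int(G^+_\lambda g_0-a_0)g_0\ \longrightarrow\ -(G^+_1g_*)(0)=(G^+_1-G_0)(0)=\frac i{4\pi}.\tag{13}$$

For $n=4$ put $m(k)=\|a_0\|_2^2$. By (8) and (9), we have $(k\partial_k)^jm=O(\ell^2)$ for $j\ge1$, and $-k\partial_km\sim\ell^2/(8\pi^2)$. Also $\ell^2/m\to0$, because $G_0$ is not square integrable at the origin.

Define
$$\kappa_j=\frac{\sigma_j^2}{\lambda}=k^{1-2\varepsilon}\quad(j\ge1),\qquad\kappa_0=\begin{cases}-4\pi i&n=3,\\ \ell^2/m&n=4.\end{cases}$$
Near $k=0$ these are symbols. All of them tend to zero, except $\kappa_0$ when $n=3$.

**Proposition 7.** There are $\lambda_0>0$, a multiplier $B_{\rm reg}:\mathfrak h\to\mathcal H$, and multipliers $r_j:\mathfrak h\to\mathbb C$ vanishing for $\lambda>\lambda_0$, such that
$$B=B_{\rm reg}+\sum_j\phi_j\,\sigma_j^{-1}\kappa_j\,r_j .$$
If there is a monopole, then $r_0\to z_*^*$ as $\lambda\to0$.

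*Proof.* For $\lambda>\lambda_0$ take $B_{\rm reg}=B$, and use Lemmas 1 and 2. From now on $\lambda\le\lambda_0$, with $\lambda_0$ small.

Let $\Pi$ be the orthogonal projection onto $\ker M(0)$, and put
$$Q=(\Pi^\perp M\Pi^\perp+\Pi)^{-1}-\Pi .$$
Since $M(0)$ is self-adjoint and Fredholm, $Q$ exists on $[0,\lambda_0]$. It is a multiplier by Lemma 2.

Let $\Phi(\lambda)$ be the operator with columns $Jva_j$. These columns tend to the basis $(\phi_j)$ of $\ker M(0)$. Put $E=\Phi^*(M-MQM)\Phi$. Whenever $E$ is invertible,
$$M^{-1}=Q+(1-QM)\,\Phi E^{-1}\Phi^*(1-MQ).\tag{14}$$
To verify this, multiply on the left by $\Pi^\perp M$ and by $\Phi^*M$, and use that $\ker\Pi^\perp\cap\ker\Phi^*=0$.

By (10),
$$E_{ij}=\lambda\!\int\! a_ia_j+\int\! a_i\big(2\nabla\chi_k\cdot\nabla\psi_j+(\Delta\chi_k)\psi_j\big)+\int\! g_jG^+_\lambda g_i-\langle c_i^-,Qc_j^+\rangle .$$
By (8) and Lemma 6, each of the last three terms is $\sigma_i\sigma_j$ times a multiplier.

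For the first term, use $\|\psi_i\psi_j\|_{L^1(\Omega_l)}\le C4^l(\sigma_i\sigma_j)(2^{-l})$. There are three cases.

* If $n=3$ and one index is $0$, the power of $k$ in $\sigma_i\sigma_j$ is less than $2$. Summing over $2^l\le2/k$ shows that the term is $\sigma_i\sigma_j$ times a symbol.
* If $n=4$ and $i=j=0$, the term equals $\lambda m=\sigma_0^2/\kappa_0$.
* Otherwise the power exceeds $2$, and $\int\psi_i\psi_j=\delta_{ij}$. Summing over $2^l\ge1/(2k)$ shows that the term is $\lambda\delta_{ij}$ plus $\sigma_i\sigma_j$ times a symbol.

With diagonal matrices $\sigma$ and $\kappa$, we conclude that
$$E=\sigma(\kappa^{-1}+e)\sigma,$$
where the entries of $e$ are multipliers, continuous for $\lambda>0$.

When $n=3$, (13) and Lemma 6 give $e_{00}\to0$. So in every case $\kappa e\kappa\to0$, and hence $(e\kappa)^2\to0$. After decreasing $\lambda_0$, Cramer's rule and Lemma 2(a) show that
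$$(1+e\kappa)^{-1}=(1-e\kappa)\big(1-(e\kappa)^2\big)^{-1}$$
is a multiplier. In particular, $E^{-1}=\sigma^{-1}\kappa(1+e\kappa)^{-1}\sigma^{-1}$ exists.

The components of $t=\sigma^{-1}\Phi^*(1-MQ)Z^*$ are the multipliers
$$t_i=\sigma_i^{-1}(\Gamma g_i-ZQ^*c_i^-)^*.$$
Put $r=(1+e\kappa)^{-1}t$. Then (14) gives the stated decomposition, with
$$B_{\rm reg}=QZ^*-\sum_j\sigma_j^{-1}(\beta_j+Qc_j^+)\,\kappa_jr_j .$$
This is a multiplier by Lemma 6.

Finally, $r_0=t_0-\sum_je_{0j}\kappa_jr_j$. The sum tends to zero, and $t_0\to z_*^*$ by (12) and Lemma 6. ∎

## 6. Proofs of Theorems 1 and 2

Put $\rho=k^{1/2+\varepsilon}$. For $j\ge1$ put $F_j=Z\phi_j/\rho=\kappa_jz_j$. This is a multiplier: use the first expression for $k\ge1$ and the second for $k\le1$. It is continuous and vanishes at $0$ and $\infty$. Formula (4) and Proposition 7 give
$$W_--1=-2\pi i\Big[Z\,\Theta\,B_{\rm reg}+\sum_{j\ge1}F_j\,\Theta_\rho\,r_j+z_0\,\Theta_{\sigma_0}\,\kappa_0r_0\Big],\tag{W}$$
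$$S-1=-2\pi i\Big[ZB_{\rm reg}+\sum_{j\ge1}F_jr_j+z_0\kappa_0r_0\Big].\tag{S}$$
The last terms are present only if there is a monopole.

### Proof of Theorem 1

Given $p\in I_n$, choose $\varepsilon<1/2-|s_p|$. By Lemma 3, $\Theta$ and $\Theta_\rho$ are bounded on $X_p$. So is $\Theta_{\sigma_0}$ when $n=3$, where $b=1/2$. All other factors in (W) are multipliers. Thus $W_-$ is bounded on $L^p$ when $V$ is not exceptional. The interval $I_n$ is invariant under $p\mapsto p'$, so the same holds for $W_-^*$.

In the exceptional case $b=1$, and Lemma 3 applies for $p<2$. For such $p$, multipliers act pointwise on all of $X_p$ by the Hausdorff–Young inequality. So (W) again gives the bound. ∎

### Proof of Theorem 2(a)

Continuity on $(0,\infty]$ and the value $S(\infty)=1$ follow from (4). As $\lambda\to0$, all terms in (S) vanish except the monopole term for $n=3$. There $\|z_*\|^2=1/(4\pi^2)$, so the limit is
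$$(-2\pi i)(-4\pi i)\,z_*z_*^*=-2P_0 .\qquad∎$$

### Proof of Theorem 2(b)

Apply Lemma 4 to $Z\Theta$, to $F_j\Theta_\rho$ and, if $n=3$, to $z_0\Theta_{\sigma_0}$. Comparing (W) with (S) proves the formula for $W_-$, except when $n=4$ and there is a monopole.

In that case, split the kernel in the last term of (W):
$$\frac1{\mu-\lambda-i0}=\frac{\min(1,\lambda/\mu)}{\mu-\lambda-i0}+\frac{1_{\mu>\lambda}}\mu .$$
The first part carries the total weight $\min(\mu/\lambda,\lambda/\mu)^{1/2}\ell(\mu)/\ell(\lambda)$. The factor $\kappa_01_{\lambda\le\lambda_0}$ vanishes at both ends. So by (K), this weight can be replaced by $(\mu/\lambda)^{1/4}$ with a compact error. By Lemma 4, this part contributes $-2\pi iR(A)z_0\kappa_0r_0$ modulo compacts. Hence
$$W_-\equiv1+R(A)(S-1)+Y,$$
where $Y$ comes from the second part.

Let $\Psi(\lambda)=-Z(\lambda)\phi_0/\lambda=-\sigma_0z_0/\lambda$. This is the spectral representation of $\psi_0$. It is square integrable away from $\lambda=0$, since $\psi_0\in\dot H^1$. The kernel of $Y$ is $-1_{\mu>\lambda}\Psi(\mu)\,y(\lambda)$, where
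$$y=-\frac{\sigma_0r_0}{\lambda m}=\frac{\Psi^*+o(\|\Psi\|)}m\qquad(\lambda\to0).$$
If $\psi_0\in L^2$, this kernel is Hilbert–Schmidt, and (1) follows.

If $\psi_0\notin L^2$, define
$$\tau(\lambda)=1+\int_\lambda^\infty\|\Psi(\mu)\|^2d\mu,\qquad(\mathcal Cf)(\mu)=\Psi(\mu)\int_0^\mu\frac{\langle\Psi(\lambda),f(\lambda)\rangle}{\tau(\lambda)}\,d\lambda .\tag{15}$$
The map $u\mapsto(u\circ\tau)\Psi$ is an isometry from $L^2(1,\infty)$ into $L^2(\mathbb R_+;\mathfrak h)$. The operator $\mathcal C$ vanishes on the orthogonal complement of its range. On the range it acts as
$$\mathcal C_0u(t)=\int_t^\infty u(s)\,\frac{ds}s .$$
Multiplying kernels gives
$$(1-\mathcal C_0)(1-\mathcal C_0)^*=1,\qquad(1-\mathcal C_0)^*(1-\mathcal C_0)=1-\langle t^{-1},\cdot\rangle\,t^{-1}.$$
So $\|\mathcal C_0\|\le2$, and $1-\mathcal C$ is Fredholm of index $1$.

By (12), $-k\partial_k\tau=2\ell^2\|z_0\|^2\sim\ell^2/(8\pi^2)\sim-k\partial_km$. Both $m$ and $\tau$ diverge, so $m/\tau\to1$.

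Given $\eta>0$, the kernel of $Y+\mathcal C$ is therefore bounded for small $\lambda$ by
$$\eta\,1_{\mu>\lambda}\|\Psi(\mu)\|\|\Psi(\lambda)\|/\tau(\lambda).$$
That part has norm at most $2\eta$, and the rest of the kernel is Hilbert–Schmidt. Hence $Y\equiv-\mathcal C$.

The operators $1_{[\eta,\infty)}(H_0)\,\mathcal C$ and $\mathcal C\,1_{[\eta,\infty)}(H_0)$ are Hilbert–Schmidt, and $S(0)=1$. So $(S-1)\mathcal C$ and $\mathcal C(S^*-1)$ are compact. In particular,
$$W_-\equiv\big(1+R(A)(S-1)\big)(1-\mathcal C).\tag{16}$$
In all cases the formula for $W_+$ follows from $W_+=W_-S^*$. ∎

### Proof of Theorem 2(c)

The Schatten-class restriction theorem of Frank and Sabin [FS] gives
$$\sup_\lambda\|Z^*Z\|_{\mathfrak S_{n-1}}\le C\|V\|_{n/2}.$$
So $S-1$ is bounded in $\mathfrak S_{n-1}$ for $\lambda\ge\lambda_0$.

For $\lambda\le\lambda_0$, (14) shows that $S-1+2\pi iZQZ^*$ has rank at most $\dim\mathcal N$. Its norm is bounded because $S$ is unitary. So $S-1$ is bounded in $\mathfrak S_{n-1}$ there too. By (a), $S-1$ is then continuous in $\mathfrak S_n$ on $[0,\infty]$. Thus $\det_nS$ is continuous and nonzero.

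We use the index theorem of Gohberg–Krein type underlying [KR]; see also [Ri].

> Let $U(\lambda)$ be unitary, with $U-1$ compact and norm continuous on $[0,\infty]$ and $U(\infty)=1$. Suppose that $1+R(a)(U(0)-1)$ is unitary for all $a\in\mathbb R$. Then $1+R(A)(U-1)$ is Fredholm. Its index is the winding number of the loop formed by $a\mapsto1+R(a)(U(0)-1)$ followed by $\lambda\mapsto U(\lambda)$, with both parameters increasing.

For the sign, note that when $U(0)=1$ this is the Toeplitz index theorem on the subspace $\{A>0\}=\{A_+<0\}$.

For loops continuous in $1+\mathfrak S_n$, the winding number equals that of $\det_n$. This follows by finite-rank approximation, because for matrices $\det_n/\det$ is the exponential of a single-valued function.

Take $U=S$. The first arc is constant unless $n=3$ and there is a resonance. In that case $1-2R(a)$ runs from $1$ through $i$ to $-1$, and the argument of $\det_n$ increases by $\pi$. Therefore
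$$\operatorname{ind}\big(1+R(A)(S-1)\big)=\frac{\delta(\infty)-\delta(0)}\pi+\begin{cases}1/2&n=3\text{ with a resonance},\\0&\text{otherwise.}\end{cases}$$
Completeness gives $\operatorname{ind}W_-=-N$. Now use (1), or (16) for a four-dimensional resonance. ∎

## 7. Proof of Theorem 3

Suppose that $N<\infty$ and that $W_-$ and $W_-^*$ are bounded on $L^p$. The finite-rank projection $1-W_-W_-^*$ is then bounded on $L^p$ and on $L^{p'}$. So every eigenfunction lies in $L^p\cap L^{p'}$.

**(a)** The potential $-\pi^21_{|x|<1}$ on $\mathbb R^3$ has a zero-energy eigenfunction equal to $x_1/|x|^3$ for $|x|>1$. It lies in no $L^r$ with $r\le3/2$.

**(b)** Let $\psi=\langle x\rangle^{-n/2}/\log(2+|x|^2)$ and $V=\Delta\psi/\psi=O(\langle x\rangle^{-2})$. Then $\psi$ is a positive ground state and is the only eigenfunction. It lies in no $L^r$ with $r<2$.

Next let $V=c|x|^{-2}1_{|x|>1}$ with $c>0$ small. Matching Bessel functions at $|x|=1$ shows that, on radial functions,
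$$S(\lambda)\to s=e^{i\pi(\nu-\sqrt{\nu^2+c})}\notin\mathbb R\qquad(\lambda\to0).$$
Suppose (1) holds. Apply it to the weakly null family $U_tf$, with $f$ radial and $t\to\infty$. Since $W_-$ is an isometry, we get $|1+R(a)(s-1)|=1$ for all $a$. But the square of this modulus at $a=0$ is $1+\operatorname{Im}s\neq1$.

**(c)** Write (4) as
$$W_--1=-2\pi i\,\Gamma\,\Theta\,V(1+G^+V)^{-1}\Gamma^*.$$
By Lemma 1 with $p=2$, $W_\pm(V)$ extend to bounded analytic functions, with values in the operators on $L^2$, on a small ball of complex $L^{3/2}$. The linear term of $W_--W_+$ is $S_1(V)=-2\pi i\,\Gamma V\Gamma^*$.

Suppose that $W_\pm(V)$ are bounded on $L^p$ for all small real $V$. By Baire's theorem the bound is uniform on a real ball about some small $V_0$. By translation invariance, it is uniform on the balls about $V_0(\cdot-y)$ as well.

As $|y|\to\infty$, multiplication by $V_0(\cdot-y)$ tends strongly to zero from $L^6_x(X_2)$ to $L^{6/5}_x(X_2)$. Hence $W_\pm(V+V_0(\cdot-y))\to W_\pm(V)$ strongly. So the bound is uniform on a real ball about $0$.

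Let $r=\min(p,p')<6/5$, and let $L$ be a large integer. Choose nonzero smooth functions $\varphi,\zeta\ge0$, supported in $[1,2]$ and $[0,1/10]$ respectively. Choose a real Schwartz function $\phi$ with $\hat\phi=1$ on $|\xi|\le4$. Put
$$\hat f(k\omega)=\varphi(k)\,\zeta\big(L(1-\omega_1)\big),\qquad V=\sum_{j=L}^{2L}\pm\,\phi(\cdot-je_1).$$
Then $\|V\|_{3/2}\le CL^{2/3}$. Also $\|f\|_r\le CL^{1/r-1}$, since $\hat f$ is a bump function on a $1\times L^{-1/2}\times L^{-1/2}$ box.

The function $S_1(\phi(\cdot-je_1))f$ is radial about $je_1$. At distance $s$ from that point it equals
$$\frac c{Ls}\iint k^2\varphi(k)\zeta(u)\,e^{ikj(1-u/L)}\sin(ks)\,du\,dk .$$
Its modulus is at least $c'L^{-2}$ when $|s-j|\le1/10$. The halves of these shells where $x_1>j$ are disjoint, and each has volume comparable to $L^2$. Averaging over the signs, we find a choice for which
$$\|S_1(V)f\|_{L^r(|x|\le5L)}\ge c\,L^{3/r-2}.\tag{17}$$

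Take $g$ supported in $|x|\le5L$ with $\|g\|_{r'}=1$. For a small fixed $c_1>0$, consider
$$t\longmapsto\|f\|_r^{-1}\big\langle g,(W_--W_+)(tc_1L^{-2/3}V)f\big\rangle .$$
If $p>2$, interchange $f$ and $g$ in the pairing; note that $S_1(V)$ is skew-adjoint.

This function is $O(1)$ on $[-1,1]$ and $O(L^C)$ on the disc $|t|\le2$. Truncate its Taylor series at degree $C'\log L$ and apply Bernstein's inequality for polynomials. Its derivative at $0$ is then $O(\log L)$. Hence the left side of (17) is at most $CL^{2/3}L^{1/r-1}\log L$. This forces $r\ge6/5$, a contradiction. ∎

**Remark.** Theorem 3(a) settles the range in which $W_\pm$ and $W_\pm^*$ are bounded for every $V\in L^{3/2}(\mathbb R^3)$. I have not determined the optimal range under the extra assumption $\mathcal N=0$, nor the optimal range for $n\ge4$.
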